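# A short proof of polynomial equidistribution for expanding unipotent orbits, without the Schubert condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Z. Lin's effective equidistribution theorem for arithmetic quotients of perfect Lie groups, and we remove its Schubert hypothesis. The proof uses neither Bourgain's projection theorem nor any sum-product or decoupling estimate. The required closing lemma is proved directly, by counting and linear algebra.

## 1. Introduction

Let $\mathbf G\le \mathrm{SL}_N$ be a connected perfect $\mathbb Q$-group. Put $G=\mathbf G(\mathbb R)^\circ$, $\Gamma=G\cap \mathrm{SL}_N(\mathbb Z)$ and $X=G/\Gamma$. Give $X$ its Haar probability measure $m_X$ and the metric $d_X$ coming from a right-invariant Riemannian metric on $G$. Write $\mathrm{inj}(x)\le 1$ for the injectivity radius.

Let $H<G$ be the identity component of the real points of a semisimple $\mathbb R$-subgroup without compact factors. Including the other components would not affect periodicity, and would change volumes by a bounded factor. Write $\mathfrak g=\mathfrak h\oplus V$ with $V$ invariant under $H$, and put $n=\dim V$.

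Let $\mathbf a\in\mathfrak h$ project nontrivially to each simple factor, with $\mathrm{ad}\,\mathbf a$ diagonalizable over $\mathbb R$. Put $a_t=\exp(t\mathbf a)$ and let $U<H$ be its expanding horospherical subgroup. Let $B\subset U$ be the exponential of the unit ball, and normalize Haar measure so that $|B|=1$.

**Theorem 1.** *Suppose that $V$ is irreducible. There are $A_0$, $A_1>A_2\ge1$ and $\kappa>0$, depending only on these data, with the following property. For all $x_0\in X$, $R\ge A_0\,\mathrm{inj}(x_0)^{-A_0}$ and $T\ge R^{A_1}$, at least one of the following holds.*

1. *For every bounded Lipschitz function $\phi$,*
$$\Big|\int_B\phi(a_{\log T}ux_0)\,du-\int\phi\,dm_X\Big|\le(\|\phi\|_\infty+\mathrm{Lip}\,\phi)\,R^{-\kappa}.$$
2. *There is $x\in X$ with $Hx$ periodic, $\mathrm{vol}(Hx)\le R$ and $d_X(x_0,x)\le T^{-1/A_2}$.*

### Previous results

Lindenstrauss, Mohammadi, Wang and Yang [LMW, LMWY] treated quasi-split groups of absolute rank two. Strömbergsson [St] and Kim [Ki] treated affine lattices. Lin [Lin, Theorem 1.1] proved Theorem 1, with a Sobolev norm dominating ours, under an additional *Schubert condition*: the $H$-orbit of the space of $U$-fixed vectors of $V$ lies in no proper Schubert variety. I know of no other proof of Lin's theorem.

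Bénard and He [BH] bypass a similar condition for Zariski-dense random walks on quotients of simple groups. Lindenstrauss, Mohammadi and Yang [LMY] outline a proof for products of $\mathrm{SL}_2$ with intermediate subgroups, based on a sum-product theorem. A short proof of Bourgain's projection theorem itself appears in [OSW].

### What is new

We keep the three-phase scheme of [BFLM, LMW]: obtain positive dimension, increase it, and finish with the spectral gap. The main tools of Lin's proof are replaced as follows.

| In [Lin] | Here |
|---|---|
| The closing lemma of [LMMSW] and an effective Łojasiewicz inequality | A counting argument (Proposition 7) |
| The Bourgain–He projection theorem [He] and the Schubert condition | A strict rank inequality and a two-point count (Lemma 8, Proposition 11) |
| Induction on families of subspaces, Gressman's Brascamp–Lieb bounds, and the multislicing theorem of [BH] | Lieb's theorem and the chain rule for entropy (Lemmas 8–10) |
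| Sheeted sets, admissible measures, and the bootstrap of [LMWY] | One covering argument (Proposition 13) |

The main idea is that a strict rank inequality leaves room in the Brascamp–Lieb inequality for one extra, arbitrary projection. Hence a measure whose projections do not gain dimension cannot concentrate in any convex set. For such measures, an argument in the style of Kaufman [Ka] gives a gain.

Theorem 1 covers new cases. One is the diagonal $\mathrm{SO}(7,1)$ in $\mathrm{SO}(7,1)^2$, where the Schubert condition fails by [BH, §1.2].

## 2. Preliminaries

Positive constants $c,C$ and implied constants depend only on the data, and may change from line to line. We write $gv$ for any linear action, and $B_r^S$ for the $r$-ball about the identity of a group $S$.

Since $\mathfrak g$ is perfect, $V$ is nontrivial. So $\mathfrak h$ is a maximal, self-normalizing subalgebra, and $\mathfrak g$ has no nonzero $H$-fixed vector. Let $G_u$ be the (unipotent) radical of $G$, and put $\bar G=G/G_u$. By maximality and irreducibility, $G_u$ is either trivial, or abelian and isomorphic to $V$ as an $H$-module. In both cases $\mathfrak h$, and hence $\mathfrak u$, projects nontrivially to each simple factor of $\bar{\mathfrak g}$. Also, the image of $H$ lies in no proper parabolic subgroup of $\bar G$.

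Let $\bar{\mathfrak g}_{\mathbb Z}$ be the image of $\mathfrak g_{\mathbb Z}=\mathfrak g\cap\mathfrak{sl}_N(\mathbb Z)$. Put $\mathrm{ht}(g\Gamma)=\max(1,1/\lambda)$, where $\lambda$ is the length of a shortest nonzero vector of $g\bar{\mathfrak g}_{\mathbb Z}$.

### Quoted results

Beyond textbook facts, we use only the following classical results.

**(A) Remez's inequality.** For a nonzero polynomial $P$ of bounded degree on a fixed ball, the set $\{|P|\le\sigma\sup|P|\}$ has measure $\ll\sigma^c$.

**(B) Reduction theory** [Bo]. Each of $\mathrm{ht}(x)$, $1/\mathrm{inj}(x)$ and $\min\{\|g\|:x=g\Gamma\}$ is $\ll$ a power of any other. Arithmetic subgroups of semisimple $\mathbb Q$-groups are lattices.

**(C) Nondivergence** [KM98; Kl, Theorem 2.2]. Let $\psi:B\to\mathrm{GL}_d(\mathbb R)$ be polynomial of bounded degree, and let $0<\rho<1$. Suppose that $\sup_B|\psi(u)v|\ge\rho^k$ for all $k$ and all nonzero decomposable $v\in\wedge^k\mathbb Z^d$. Then the $u$ for which $\psi(u)\mathbb Z^d$ has a nonzero vector shorter than $\sigma\rho$ form a set of measure $\ll\sigma^c$.

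**(D) Kempf's theorem** [Ke]. In a representation of a real semisimple algebraic group, the *null cone* is the common zero set of the homogeneous invariants of positive degree. The stabilizer of a nonzero vector in this cone lies in a proper parabolic $\mathbb R$-subgroup.

**(E) Spectral gap** [KM96, §2.4; KS]. For smooth $\psi$ of mean zero on $G_u\backslash X$ and $g\in\bar G$,
$$|\langle g\psi,\psi\rangle|\ll\mathcal S(\psi)^2\big(\min_i\|\mathrm{Ad}(g)|_{\bar{\mathfrak g}_i}\|\big)^{-c}.$$
Here the $\bar{\mathfrak g}_i$ are the simple factors and $\mathcal S$ is a fixed $L^2$ Sobolev norm.

**(F) Lieb's theorem** [Lie], in entropy form [CC]. Let $L_i$ be linear maps on $\mathbb R^n$ and let $c_i>0$ satisfy $\sum c_i\operatorname{rk}L_i=n$. Write $\mathsf h$ for differential entropy, computed in the image of $L_i$. Any lower bound for $\sum c_i\mathsf h(L_iY)-\mathsf h(Y)$ valid for all nondegenerate Gaussians is valid for all $Y$ with bounded, compactly supported density.

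### Elementary facts

Let $U^-,P^-,P^+$ be the connected subgroups of $H$ corresponding to the eigenvalues $<0$, $\le0$, $\ge0$ of $\mathrm{ad}\,\mathbf a$. For $t\ge0$, conjugation by $a_t$ is uniformly Lipschitz on $P^-$, as is conjugation by $a_{-t}$ on $P^+$.

Let $\nu_t$ be the law of $a_tu$ with $u$ uniform in $B$, and put $\Delta_t=\det(\mathrm{Ad}(a_t)|_{\mathfrak u})$. Fix a small $\eta_0>0$ and put
$$\mathsf Q(\eta,r)=B^H_\eta\exp(B^V_r),\qquad \mathsf Q_r=\mathsf Q(\eta_0,r).$$

Since $a_\ell u'a_tu=a_{t+\ell}(a_{-t}u'a_t)u$, we have in total variation
$$\|\nu_{t+\ell}-\nu_\ell*\nu_t\|\ll e^{-ct}.\tag{1}$$
If $a_tu$ and $a_tu'$ both lie in $B^H_{\eta_0}h$, then $a_tu'u^{-1}a_{-t}$ is bounded. Hence
$$|\{u:a_tu\in B^H_{\eta_0}h\}|\ll\Delta_t^{-1}\qquad(h\in H).\tag{2}$$
Finally, $P^-U$ is open in $H$. So for $u\in B$ and $b\in B^H_\eta$ with $\eta\le\eta_0$,
$$ub=pu',\qquad p\in B^{P^-}_{O(\eta)},\quad u'\in U,\tag{3}$$
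and $u\mapsto u'$ is $O(\eta)$-close to the identity in $C^1$.

**Lemma 2** (cf. [Sh]). *Let $W$ be a finite-dimensional representation of $H$ without nonzero fixed vectors. For $0\ne w\in W$, $t\ge0$ and $\sigma>0$,*
$$|\{u\in B:|a_tuw|\le\sigma e^{ct}|w|\}|\ll\sigma^c .$$
*The same holds for $a_{-t}$ and any fixed ball in $U^-$.*

*Proof.* Let $W_{\le0}$ be the sum of the nonpositive eigenspaces of $\mathbf a$. Suppose $Uw\subset W_{\le0}$. Then $P^-Uw\subset W_{\le0}$, so $Hw\subset W_{\le0}$ by analyticity. On the span of $Hw$, the element $\mathbf a$ has trace zero, so it acts trivially. Since $\mathbf a$ lies in no proper ideal, $H$ fixes $w$, a contradiction. By compactness, the polynomial $u\mapsto uw \bmod W_{\le0}$ therefore has supremum $\gg|w|$ on $B$. Apply (A). ∎

**Lemma 3.** *Let $\mathcal E\subset Ba_{-t}B^H_{\eta_0}$ be $\eta$-separated, with $\eta\le1$. Then*
$$\#\mathcal E\ll\eta^{-\dim H}\Delta_t\,\big|\{u^-\in B_C^{U^-}:a_{-t}u^-\in B^H_C\mathcal E\}\big|\ll\eta^{-\dim H}\Delta_t .$$

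*Proof.* Decompose $B^H_{\eta_0}$ along $P^+U^-$. Each $h\in\mathcal E$ then has the form $ba_{-t}u_h$, with $b\in H$ and $u_h\in U^-$ bounded. The set $(a_tB_1^{U^-}a_{-t})u_h$ has measure $\asymp\Delta_t^{-1}$, and its elements $u^-$ satisfy $a_{-t}u^-\in B^H_Ch$. By separation, each $u^-$ arises from $O(\eta^{-\dim H})$ elements $h$. ∎

## 3. Periodic orbits and the closing lemma

Lemmas 4 and 6 are standard Margulis function estimates (cf. [EM, LMW, SS]). We include their proofs.

**Lemma 4.** *For some $s\in(0,1]$, we have $\int\mathrm{ht}(hx)^s\,d\nu_t(h)\ll e^{-ct}\mathrm{ht}(x)^s+1$.*

*Proof.* Let $x=g\Gamma$ and let $v\in\wedge^k\bar{\mathfrak g}_{\mathbb Z}$ be nonzero and decomposable. Write $gv=v_0+v_1$, with $v_0$ fixed by $H$ and $v_1$ in the invariant complement of the fixed vectors. Lemma 2 gives $\sup_B|a_tugv|\gg|v_0|+e^{ct}|v_1|$.

Choose finitely many homogeneous generators, with integer coefficients, for the $\bar G$-invariant polynomials. If $|gv|$ is below a small constant, their values at $v$ are integers of modulus less than 1. Thus $gv$ lies in the null cone. By (D), this closed cone contains no nonzero $H$-fixed vector. So $|v_1|\gg|gv|\gg\mathrm{ht}(x)^{-k}$, the last step by Minkowski's theorem.

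Hence (C) applies with $\rho\gg\min(1,e^{ct}/\mathrm{ht}(x))$. Integrating its tail bound proves the lemma. ∎

For the rest of this section let $W=\wedge^{\dim H}\mathfrak g$, with lattice $W_{\mathbb Z}$. Let $v_H$ be a unit vector in $\wedge^{\dim H}\mathfrak h$. Its annihilator in $\mathfrak g$ is $\mathfrak h$. For $D\ge1$ put
$$Y_D=\{g\Gamma:\lambda v_H\in gW_{\mathbb Z}\text{ for some }0<\lambda\le D\},$$
$$d_D(x)=\inf\big(\{1\}\cup\{|w|:w\in V,\ \exp(w)x\in Y_D\}\big).$$
The set $Y_D$ is $H$-invariant.

**Lemma 5.** *(a) The set $\{w\in B^V_{\eta_0}:\exp(w)x\in Y_D\}$ is $cD^{-2}\mathrm{ht}(x)^{-C}$-separated.*

*(b) For $y\in Y_D$, the orbit $Hy$ is periodic and $\mathrm{vol}(Hy)\ll D^{2n}$.*

*Proof.* (a) Write $x=g\Gamma$ with $\|g\|\ll\mathrm{ht}(x)^C$. Distinct $w,w'$ in the set give $v,v'\in W_{\mathbb Z}$ with $gv=\lambda\exp(-w)v_H$ and $gv'=\lambda'\exp(-w')v_H$. These are not parallel, because $\mathfrak h$ is self-normalizing. Thus
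$$\|g\|^{-C}\ll|gv\wedge gv'|\ll D^2|w-w'|.$$

(b) If $y=g\Gamma$, then $g^{-1}\mathfrak h$ is a rational semisimple subalgebra, so $Hy$ is periodic by (B). Letting $t\to\infty$ in Lemma 4 shows that a fixed compact set carries half the mass of every $H$-invariant probability measure. Cover this set by $O(1)$ sets $\mathsf Q(\eta_0,\eta_0)x_i$. By (a), each contains $O(D^{2n})$ plaques of $Hy$. ∎

**Lemma 6.** *There are $s'\in(0,1]$ and $K\ge1$ such that, for every $D\ge1$, the function $f_D=D^{-1}d_D^{-s'}+K\,\mathrm{ht}^s$ satisfies*
$$\int f_D(hx)\,d\nu_t(h)\ll e^{-ct}f_D(x)+1 .$$

*Proof.* Take $s'$ small. By Lemmas 2 and 4, we can fix $\ell$ such that
$$\int|hw|^{-s'}d\nu_\ell\le\tfrac14|w|^{-s'}\quad(0\neq w\in V),\qquad \int\mathrm{ht}(hx)^sd\nu_\ell\le\tfrac14\mathrm{ht}(x)^s+O(1).$$
The set $\{w\in V:\exp(w)x\in Y_D\}$ is $H$-equivariant in $x$. By Lemma 5(a), all its elements but at most one have norm $\gg D^{-2}\mathrm{ht}(x)^{-C}$. Therefore
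$$\int d_D(hx)^{-s'}d\nu_\ell\le\tfrac14d_D(x)^{-s'}+O(D\,\mathrm{ht}(x)^s).$$
For large $K$ this gives $\int f_D(hx)\,d\nu_\ell\le\frac12f_D(x)+O(1)$, which we iterate.

Write $t=j\ell+t'$ with $0\le t'<\ell$. The measure $\nu_\ell^{*j}$ is the law of $a_{j\ell}\tilde u$, where $\tilde u\in U$ is bounded independently of $j$. So $\nu_t\le C\nu_\ell^{*j}*\nu'$, where $\nu'$ is the law of $a_{t'}u'$ with $u'$ uniform in a large fixed ball of $U$. Since $f_D(hx)\ll f_D(x)$ for bounded $h\in H$, the lemma follows. ∎

**Proposition 7 (closing lemma).** *There are $c_1,C_1>0$ with the following property. Let $t\ge C_1$, $D=e^{C_1t}$ and $0<r\le1/D$. If*
$$(\nu_t*\delta_x)(\mathsf Q_ry)\ge\mathrm{ht}(x)^{C_1}e^{-c_1t}$$
*for some $y\in X$, then $d_D(x)\le Dr$.*

*Proof.* We take $c_1$ small and $C_1$ large. The hypothesis forces $\mathrm{ht}(x)\le e^t$, so $x=g\Gamma$ with $\|g\|\le e^{O(t)}$. Write $\approx$ for equality up to $e^{O(t)}r$, with implied constants independent of $C_1$.

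As in [EMV], we use the following consequence of Cramer's rule.

(∗) Let $A$ be an integer matrix with $O(1)$ columns and entries of size at most $e^{O(t)}$. Then $\ker A$ is spanned by integer vectors of norm at most $e^{O(t)}$, and $\mathrm{dist}(v,\ker A)\le e^{O(t)}|Av|_\infty$ for all $v$.

*Step 1: many returns.* Let $E=\{u\in B:a_tux\in\mathsf Q_ry\}$. For $u\in E$, write $a_tux=b_u\exp(w_u)y$ with $b_u\in B^H_{\eta_0}$ and $w_u\in B_r^V$. Put $h_u=(a_tu)^{-1}b_u$, so that $x=h_u\exp(w_u)y$. For $u,u'\in E$ there is then $\gamma_{uu'}\in\Gamma$, of norm at most $e^{O(t)}$, with
$$g\gamma_{uu'}g^{-1}=h_u\exp(w_u)\exp(-w_{u'})h_{u'}^{-1}\approx h_uh_{u'}^{-1}.$$

Let $\eta=c\,\mathrm{inj}(x)$. If $d(h_u,h_{u'})\le\eta$, then $\gamma_{uu'}=e$. In that case $h_{u'}^{-1}h_u\exp(w_u)=\exp(w_{u'})$, so $h_u=h_{u'}$. Thus the set $\mathcal E=\{h_u:u\in E\}$ is $\eta$-separated. By (2), $\#\mathcal E\gg\Delta_t|E|$.

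*Step 2: common fixed vectors are almost fixed by $H$.* Let $W'\subset W$ be the space fixed by all the $\gamma_{uu'}$. Take a basis of $W'$ as in (∗), and let $v$ be a basis vector. Write $gv=v_0+v_1$ as in Lemma 4. We claim that $v_1\approx0$.

We have $h_uh_{u'}^{-1}v_1\approx v_1$. If $|v_1|$ exceeds the error in this relation, then $|h_uh_{u'}^{-1}v_1|\le2|v_1|$ for all $u,u'\in E$. Since $|E|\ge e^{-c_1t}$, Lemma 2 provides $u'\in E$ such that
$$v_2=h_{u'}^{-1}v_1=b_{u'}^{-1}a_tu'v_1$$
has norm at least $|v_1|$. Then $|hv_2|\le2|v_2|$ for all $h\in\mathcal E$. By Lemma 3, we have $|a_{-t}u^-v_2|\ll|v_2|$ on a subset of $B_C^{U^-}$ of measure $\gg\eta^{\dim H}|E|\gg e^{-c_1t}$. This contradicts Lemma 2 and proves the claim.

*Step 3: a rational subalgebra near $\mathfrak h$.* Let $\mathfrak m\subset\mathfrak g$ be the annihilator of $W'$. By (∗), it is a subalgebra spanned by integer vectors of norm at most $e^{O(t)}$. By Step 2 and (∗), every unit vector of $\mathfrak h$ is $\approx$ a vector of $g\mathfrak m$.

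Conversely, $\gamma_{uu'}g^{-1}v_H\approx g^{-1}v_H$, so by (∗) the vector $g^{-1}v_H$ is $\approx$ a vector of $W'$. Each unit vector $Z\in g\mathfrak m$ therefore satisfies $Zv_H\approx0$, and so is $\approx$ a vector of $\mathfrak h$. Hence $g\mathfrak m$ is the graph of a linear map $f:\mathfrak h\to V$ with $f\approx0$.

*Step 4: rigidity of $\mathfrak h$.* We recall the classical argument. Conjugating by $\exp w$, with $w\in V$, changes $f$ by the coboundary $[w,\cdot]$ to first order. By the implicit function theorem, some $w\approx0$ makes the new map $f'$ orthogonal to all coboundaries. Whitehead's lemma $H^1(\mathfrak h,V)=0$ then gives $|f'|\ll|df'|$. The graph of $f'$ is a subalgebra, so $|df'|\ll|f'|^2$. As $f'$ is small, $f'=0$.

Thus $\exp(w)g\mathfrak m=\mathfrak h$. Wedging the integer basis of $\mathfrak m$ shows that $\exp(w)x\in Y_D$, and $|w|\le Dr$, once $C_1$ is large. ∎

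## 4. Dimension gain in the representation $V$

Let $\lambda_0<\dots<\lambda_q$ be the eigenvalues of $\mathbf a$ on $V$, where $q\ge1$. Choose an inner product making the eigenspaces $V_j$ orthogonal. For $1\le j\le q$, let $\pi_j$ be the orthogonal projection onto $V_j\oplus\dots\oplus V_q$, and let $k_j$ be its rank. Put $\pi=\pi_q$, $k=k_q$ and $F=V_q$.

### 4.1. A strict rank inequality

The weak inequality below is known [Lin, BH]. We need its strictness, which replaces the Schubert condition.

**Lemma 8.** *Every subspace $S\subset V$ satisfies*
$$\max_{u\in U}\dim\pi_j(uS)\ge\frac{k_j}n\dim S .$$
*The inequality is strict if $j=q$ and $0\ne S\ne V$.*

*Proof.* The kernel of $\pi_j$ is $P^-$-invariant and $P^-U$ is open. So the left side equals $\dim\pi_j(hS)$ for generic $h\in H$. The difference $f(S)$ of the two sides is therefore $H$-invariant and lower semicontinuous, and
$$f(S+S')+f(S\cap S')\le f(S)+f(S').$$
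Its minimizers form an $H$-invariant family closed under sums and intersections. The sum of all minimizers is $0$ or $V$, so $\min f=0$.

Now let $j=q$, and let $d$ be the least positive dimension of a minimizer. The minimizers of dimension $d$ form a compact $H$-invariant set. The group $\{a_t\}U$ is connected and triangularizable over $\mathbb R$, so it fixes one of them, say $S$.

Let $M$ be the connected centralizer of $\mathbf a$ in $H$. It acts irreducibly on $F$. Indeed, by Poincaré–Birkhoff–Witt, an $M$-submodule $F_0\subset F$ generates an $H$-module whose intersection with $F$ is $F_0$.

The space $S'=\sum_{z\in M}zS$ is an $MU$-invariant minimizer, so $\dim\pi S'=\frac kn\dim S'>0$. Hence $\pi S'=F$, and then $S'=V$. By minimality of $d$, each $zS$ either lies in a given sum of such spaces or meets it trivially. So $V$ is a direct sum of spaces $zS$.

The trace of $\mathbf a$ is the same on each summand and is zero on $V$, so it is zero on $S$. Thus $a_t$ and $U$ fix the line $\wedge^dS$ pointwise. By Lemma 2, so does $H$. Hence $S=V$. ∎

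### 4.2. Two entropy inequalities

Let $[x]_r$ be the dyadic cube of $V$ containing $x$ whose side lies in $(r/2,r]$. Write $\mathsf H$ for Shannon entropy. Given a bounded random vector $\xi\in V$, a linear map $L:V\to V$ and scales $r>r'$, define the *excess*
$$\mathrm{ex}(L;r,r')=\mathsf H([L\xi]_{r'}\mid[\xi]_r)-\frac{\operatorname{rk}L}n\,\mathsf H([\xi]_{r'}\mid[\xi]_r).$$

In this section $\mu$ is a compactly supported probability measure on $V$. Let $B_2\subset U$ be the exponential of the ball of radius 2, and let $\mathbb P$ be the product of normalized Haar measure on $B_2$ with $\mu$.

Brascamp–Lieb inequalities are used for estimates like (a) below in [Lin, BH]. Part (b) is the additional inequality that strictness provides.

**Lemma 9.** *There is $m_0$ with the following property. Let $m\ge m_0$, $b\ge1$, and let $\mathcal B\subset B_2\times V$ satisfy $\mathbb P(\mathcal B)\ge e^{-b}$. Then there are $u_1,\dots,u_m\in B_2$ such that*
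$$A=\{x:(u_i,x)\in\mathcal B\text{ for all }i\}$$
*has $\mu(A)\ge\frac12e^{-mb}$, and such that, for all $\xi$, all $r>r'$, all $j$ and all orthogonal projections $\varpi$:*

*(a)* $\ \frac1m\sum_i\mathrm{ex}(\pi_ju_i;r,r')\ge-O\big(mb+m^{-1}\log(r/r')\big)$;

*(b)* $\ \frac1m\sum_i\mathrm{ex}(\pi u_i;r,r')+\frac1{2n^2}\mathrm{ex}(\varpi;r,r')\ge-O(mb)$.

*Proof. A criterion.* For $I\subset\{1,\dots,n\}$ put $\theta_I(d)=\#(I\cap[1,d])-d\,\#I/n$. Consider maps $L_i$ of norm $O(1)$, weights $c_i>0$ of total $O(1)$, and $0<\sigma<1$. Suppose that for every orthonormal basis $(f_a)$ there are sets $I_i$ of size $\operatorname{rk}L_i$ with
$$\Big|\bigwedge_{a\in I_i}L_if_a\Big|\gg\sigma,\qquad\sum_ic_i\theta_{I_i}(d)\ge0\quad(0<d<n).$$
We claim that
$$\sum_ic_i\,\mathrm{ex}(L_i;r,r')\ge-O(\log(2/\sigma)).\tag{4}$$

Let $Y$ be Gaussian, with principal axes $f_a$ and coordinate entropies $s_1\ge\dots\ge s_n$. The Cauchy–Binet formula gives $\mathsf h(L_iY)\ge\sum_{a\in I_i}s_a-O(\log(2/\sigma))$. Summing by parts,
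$$\sum_ic_i\Big(\mathsf h(L_iY)-\frac{\operatorname{rk}L_i}n\mathsf h(Y)\Big)\ge\sum_{d<n}(s_d-s_{d+1})\sum_ic_i\theta_{I_i}(d)-O(\log(2/\sigma)).$$
The double sum is nonnegative. By (F), the left side is also at least $-O(\log(2/\sigma))$ for $Y=\xi+r'\zeta$, where $\zeta$ is independent of $\xi$ and uniform in the unit cube. For this $Y$,
$$\mathsf h(Y)\ge\mathsf H([\xi]_{r'})+n\log r'-O(1),\qquad \mathsf h(L_iY)\le\mathsf H([L_i\xi]_{r'})+\operatorname{rk}L_i\log r'+O(1).$$
Applying this conditionally on $[\xi]_r$ proves (4).

*Choice of the $u_i$.* Call $I$ *$j$-admissible* if $\#I=k_j$ and $\theta_I(d)\ge0$ for $0<d<n$. When $j=q$, require $\theta_I(d)\ge1/n$ instead. For an orthonormal basis $f$ put
$$P_{f,j}(u)=\sum_{I\ j\text{-admissible}}\Big|\bigwedge_{a\in I}\pi_juf_a\Big|^2 .$$
This polynomial is nonzero. Indeed, for generic $u$, select the indices $a$ for which $\pi_juf_a$ is independent of its predecessors. They form an admissible set, by Lemma 8 applied to the spaces $\mathrm{span}(f_1,\dots,f_d)$.

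By compactness and (A), the event $P_{f,j}(u)\le C\sigma$ has probability $\ll\sigma^c$, uniformly in $f$. Also $P_{f,j}$ is Lipschitz in $f$, and the bases have a $\sigma$-net of size $O(\sigma^{-n^2})$. Fix a large constant $m_1$. A union bound shows that, outside a set of tuples $(u_i)$ of probability $O(2^m\sigma)$,

> for every $f$ and $j$, we have $P_{f,j}(u_i)\ge\sigma$ for all but at most $m_1$ indices $i$.

Choose $\sigma=e^{-O(mb)}$ so that this exceptional probability is below $\frac12e^{-mb}$. By Jensen's inequality, the mean of $\mu(A)$ over all tuples is at least $e^{-mb}$. So some nonexceptional tuple has $\mu(A)\ge\frac12e^{-mb}$.

*Conclusion.* Given $f$, choose for each map $\pi_ju_i$ an admissible set whose wedge has norm $\gg\sigma$, when there is one. For the remaining maps and for $\varpi$, choose any set of the right size whose wedge has norm $\gg1$. Every set satisfies $\theta_I\ge-n$.

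If $m_0$ is large, the average of $\theta_{I_i}(d)$ over $i$ is at least $1/(2n)$ for the maps $\pi u_i$. For the maps $\pi_ju_i$ it is at least $-m_1n/m$. So (4) gives (b).

For (a), apply (4) to the $\pi_ju_i$ with total weight 1, together with the $\pi u_i$ with total weight $2m_1n^2/m$. Then use the trivial bound $\mathrm{ex}(\pi u_i;r,r')\ll1+\log(r/r')$. ∎

From now on $\beta$ ranges over a fixed compact subset of $(0,1)$, on which the exponents $\epsilon$ below may depend. We will assume, over a stated range of radii, that
$$\mu(x+B_r^V)\le Mr^{\beta n}\quad\text{for all }x\in V.\tag{5}$$
Put $\Phi(r)=\mathsf H([\xi]_r)+\log(Mr^{\beta n})$. If $\xi$ has law $\mu$ conditioned on a set $A$, then in that range
$$\Phi(r)\ge\log\mu(A)-O(1).\tag{6}$$

The next lemma plays the role of multislicing in [BH].

**Lemma 10.** *Let $\tau$ be a finite-valued function of $\xi$, and let $r_0>\dots>r_J$. Let $L_1,\dots,L_J$ have norm $O(1)$ and ranks $l_1\ge\dots\ge l_J$. Suppose that $\tau$ determines $\xi$ up to $O(r_0)$, and that $(\tau,[\xi]_{r_{j-1}})$ determines $L_j\xi$ up to $O(r_j)$. Put $l_0=n$, $l_{J+1}=0$ and $v=\prod_{j=0}^Jr_j^{l_j-l_{j+1}}$. Then*
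$$\mathsf H(\tau)+\log(Mv^\beta)\ge\sum_{j=0}^J\frac{l_j-l_{j+1}}n\Phi(r_j)+\sum_{j=1}^J\mathrm{ex}(L_j;r_{j-1},r_j)-O(J).$$

*Proof.* Put $\xi_j=[\xi]_{r_j}$. The chain rule for mutual information gives
$$\mathsf H(\tau)\ge\mathsf I(\tau;\xi_0)+\sum_{j\ge1}\mathsf I(\tau;\xi_j\mid\xi_{j-1}).$$
The first term is $\mathsf H(\xi_0)-O(1)$. Given $\xi_{j-1}$, each of $\tau$ and $\xi_j$ determines $[L_j\xi]_{r_j}$ up to $O(1)$ choices. So, up to $O(1)$, the $j$-th term is at least
$$\mathsf H([L_j\xi]_{r_j}\mid\xi_{j-1})=\frac{l_j}n\big(\mathsf H(\xi_j)-\mathsf H(\xi_{j-1})\big)+\mathrm{ex}(L_j;r_{j-1},r_j).$$
Sum over $j$ and add $\log(Mv^\beta)$. ∎

### 4.3. The projection estimate

**Proposition 11.** *There is $\epsilon>0$ such that the following holds for small $\delta$. Assume (5) for $\delta\le r\le1$. Let $\mathcal P_u$ be the partition of $V$ by the values of $([x]_1,[\pi ux]_\delta)$. Then*
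$$\mathcal B=\{(u,x):\mu(\mathcal P_u(x))\ge M\delta^{\beta k+\epsilon}\}$$
*satisfies $\mathbb P(\mathcal B)\le\delta^\epsilon$.*

*Proof.* Suppose not, with $\epsilon$ small and $\delta$ small in terms of $\epsilon$. Put $\Lambda=\log(1/\delta)$.

*Step 1: removing dense boxes.* Consider rectangular boxes $E$ of any orientation, with sides in $[\delta,1]$. Whenever the part of such a box not yet removed has mass at least $M\delta^{-C_0\sqrt\epsilon}|E|^\beta$, remove that part. The process terminates. Let $A'$ be the set removed. We claim that, for a large constant $C_0$,
$$\mathbb P(\mathcal B\cap(B_2\times A'))\le\delta^\epsilon/2 .$$

If not, apply Lemma 9 to this event with $m=m_0$ and $b=O(\epsilon\Lambda)$, obtaining $u_i$ and $A$. Put $J=\lceil\epsilon^{-1/2}\rceil$ and $r_j=\delta^{j/J}$. By pigeonholing, shrink $A$ to a set of measure at least $\delta^{O(\sqrt\epsilon)}$ on which the box that removed $x$ has:

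- axes within $r_1$ of a fixed orthonormal basis $(f_a)$;
- $a$-th side in $[r_{j_a+1},r_{j_a}]$, for fixed integers $0\le j_a<J$.

Let $\xi$ have law $\mu$ conditioned on $A$. We apply Lemma 10 and (6) twice.

First take $\tau=\mathcal P_{u_i}(\xi)$ and all $L_j=\pi u_i$. Here $v=\delta^k$, and $\tau$ takes at most $(M\delta^{\beta k+\epsilon})^{-1}$ values. So
$$\sum_j\mathrm{ex}(\pi u_i;r_{j-1},r_j)\le O(\sqrt\epsilon\Lambda).$$

Next let $\tau$ be the box that removed $\xi$, and let $L_j=\varpi_j$ be the orthogonal projection onto $\mathrm{span}\{f_a:j_a\ge j\}$. Inside a cube of side $r_{j-1}$, an error $r_1$ in the axes costs $O(r_j)$, so the lemma applies. Here $v=\prod_a r_{j_a}$, and each box has volume at least $r_1^nv$. Thus $\tau$ takes at most $\delta^{C_0\sqrt\epsilon}M^{-1}(r_1^nv)^{-\beta}$ values, and
$$\sum_j\mathrm{ex}(\varpi_j;r_{j-1},r_j)\le-C_0\sqrt\epsilon\Lambda+O(\sqrt\epsilon\Lambda).$$

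Summing Lemma 9(b) over $j$ incurs an error $O(Jb)=O(\sqrt\epsilon\Lambda)$. For large $C_0$ this contradicts the last two displays, which proves the claim.

Now write $\lessapprox$ for an inequality up to a factor $\delta^{-O(\sqrt\epsilon)}$. Let $\mu_0=\mu|_{V\setminus A'}$. By John's theorem,
$$\mu_0(E)\lessapprox M|E|^\beta\tag{7}$$
for every convex set $E$ of diameter $O(1)$ and inradius $\gg\delta$.

For $u\in B_2$, let $A_u$ be the union of the cells of $\mathcal P_u$ of $\mu_0$-mass at least $\frac14M\delta^{\beta k+2\epsilon}$. For other $u$ put $A_u=\emptyset$. A cell that occurs in $\mathcal B$ but not in $A_u$ has $\mu_0$-mass at most $\delta^\epsilon/4$ times its $\mu$-mass. So the claim gives $\int\mu_0(A_u)\,du\gtrapprox1$.

*Step 2: restricting to a short curve of projections.* Choose $Z\in\mathfrak u$ with $\pi Z\ne0$. It exists because otherwise $\ker\pi$ would be $H$-invariant. Put $\rho=\delta^{1/2}$ and $u(s)=\exp(s\rho Z)u$.

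By Fubini, $\int_0^1\mu_0(A_{u(s)})\,ds\gtrapprox1$ for some $u$. By Cauchy–Schwarz, $\iint\mu_0(A_{u(s)}\cap A_{u(s')})\,ds\,ds'\gtrapprox1$. Replacing $u$ by a suitable $u(s')$, we get
$$\int_S\mu_0(A_u\cap A_{u(s)})\,ds\gtrapprox1,\qquad S=\{s:\sigma\le|s|\le1\},$$
for some $\sigma\gtrapprox1$. Each $A_{u(s)}$ consists of $\lessapprox(M\delta^{\beta k})^{-1}$ cells. A second use of Cauchy–Schwarz therefore yields a point $x$ with
$$\int_S\mu_0(A_u\cap\mathcal P_{u(s)}(x))\,ds\gtrapprox M\delta^{\beta k}.\tag{8}$$

Let $F'=\pi ZV$ and $l=\dim F'\ge1$. For $y\in V$, define $y_0\in F\cap F'^\perp$ and $y_1,y_2\in F'$ by
$$\pi u(y-x)=y_0+\rho y_1,\qquad\pi Zu(y-x)=y_2 .$$
These are independent affine coordinates, because $ZF=0$. For bounded $y-x$,
$$\pi u(s)(y-x)=y_0+\rho(y_1+sy_2)+O(\delta).$$
So every $y\in\mathcal P_{u(s)}(x)$ satisfies $|y_1+sy_2|\le C\rho$ and lies in the convex set
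$$\Omega=\{y:|y-x|\le C,\ |y_0|\le C\delta,\ |y_1|\le C\},\qquad|\Omega|\asymp\delta^k\rho^{-l}.$$

Let $\omega$ be the image of $(M|\Omega|^\beta)^{-1}\mu_0|_{A_u\cap\Omega}$ under $y\mapsto(y_1,y_2)$. It is supported in a ball of radius $O(1)$ and has three properties.

- **(i)** By (7), $\omega(E)\lessapprox|E|^\beta$ for every convex $E\subset F'\times F'$ of diameter $O(1)$ and inradius $\gg\rho$.
- **(ii)** By (8), $\int_S\omega\{|y_1+sy_2|\le C\rho\}\,ds\gtrapprox\rho^{\beta l}$.
- **(iii)** On the support of $\omega$, the coordinate $y_1$ lies in $\lessapprox\rho^{-\beta l}$ balls of radius $\rho$.

For (iii), note that the cells of $A_u$ meeting $\Omega$ lie in a bounded dilate of $\Omega$. By (7) there are $\lessapprox|\Omega|^\beta\delta^{-\beta k}$ of them, and $y_1$ varies by $O(\rho)$ on each.

*Step 3: the two-point count.* We bound the integral in (ii) from above. Put $d=\rho^{(1-\beta)/2}$. By (i), the region $|y_2|\le d$ contributes $\lessapprox(d\rho)^{\beta l}$.

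A point with $|y_2|>d$ satisfies $|y_1+sy_2|\le C\rho$ only for a set of $s$ of measure $O(\rho/d)$. Suppose it does so for some $s\in S$, and that $y_1$ lies in the ball of (iii) centred at $z$. Then $y_2$ is within $O(\rho/\sigma)$ of $\mathbb Rz$. For each ball, the contributing points thus lie in a convex set as in (i), of volume $\lessapprox\rho^{2l-1}$. Altogether,
$$\rho^{\beta l}\lessapprox(d\rho)^{\beta l}+\frac\rho d\,\rho^{-\beta l}\rho^{\beta(2l-1)}=\rho^{\beta l}(d^{\beta l}+d).$$
Hence $1\lessapprox\delta^{\beta(1-\beta)/4}$, which is false for small $\epsilon$. ∎

**Proposition 12.** *There is $\epsilon>0$ such that the following holds for each fixed $K$ and all large $t$. If (5) holds for $e^{-\lambda_qt}\le r\le e^{-\lambda_0t}$, then*
$$\mathbb P\big\{(u,x):\mu\{y:|a_tu(y-x)|\le K\}\ge Me^{-\epsilon t}\big\}\le e^{-\epsilon t}.$$

*Proof.* Let $\mathcal L_u$ be the partition by the values of $[a_tux]_1$. The mass of the ellipsoid in the statement, divided by $\mu(\mathcal L_u(x))$, has expectation $O_K(1)$. By Markov's inequality it suffices to prove the statement for $\mu(\mathcal L_u(x))$, at the cost of decreasing $\epsilon$.

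Let $r_j$ be the power of 2 in $(\frac12e^{-\lambda_jt},e^{-\lambda_jt}]$. Let $\mathcal P'_u$ be the partition by the values of $([x]_{r_{q-1}},[\pi ux]_{r_q})$, and put $v'=r_{q-1}^{n-k}r_q^k$. Proposition 11, rescaled, gives $\epsilon_1>0$ such that
$$\mu(\mathcal P'_u(x))\le e^{-\epsilon_1t}Mv'^\beta\tag{9}$$
outside an event of probability $e^{-\epsilon_1t}$.

Suppose the statement fails for an $\epsilon$ much smaller than $\epsilon_1^2$. Then (9) and $\mu(\mathcal L_u(x))\ge Me^{-\epsilon t}$ hold together with probability at least $\frac12e^{-\epsilon t}$. Apply Lemma 9 to this event with $m=\lceil\epsilon^{-1/2}\rceil$, and let $\xi$ have law $\mu$ conditioned on $A$. Put
$$E_j=\frac1m\sum_i\mathrm{ex}(\pi_ju_i;r_{j-1},r_j).$$
By (6) and Lemma 9(a), all the $\Phi(r_j)$ and $E_j$ are at least $-O(\sqrt\epsilon t)$.

Apply Lemma 10 with $\tau=\mathcal L_{u_i}(\xi)$ and $L_j=\pi_ju_i$. Here $v\asymp1$, because $\mathbf a$ has trace zero. Averaging over $i$,
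$$\sum_j\frac{\dim V_j}n\Phi(r_j)+\sum_jE_j\le\epsilon t+O(1).$$
So all the $\Phi(r_j)$ and $E_j$ are also at most $O(\sqrt\epsilon t)$. On the other hand, (9) gives
$$\frac{n-k}n\Phi(r_{q-1})+\frac kn\Phi(r_q)+E_q=\frac1m\sum_i\mathsf H(\mathcal P'_{u_i}(\xi))+\log(Mv'^\beta)\ge\epsilon_1t-O(\sqrt\epsilon t).$$
This is a contradiction. ∎

## 5. Dimension gain on $X$, and the spectral gap

Call a measure $\mu$ on $X$ *$(\alpha,r,\kappa)$-spread* if there is a measure $\mu'\le\mu$ with
$$(\mu-\mu')(X)\le r^\kappa,\qquad\mu'(\mathsf Q_ry)\le r^\alpha\quad\text{for all }y\in X.$$
Put $\ell(r)=c_0\log(1/r)$, where $c_0>0$ is fixed so that $\|\mathrm{Ad}(a_{\pm\ell(r)})\|\ll r^{-1/10}$.

**Proposition 13.** *For $\alpha$ in a compact subset of $(0,n)$ there is a uniform $\epsilon>0$ such that the following holds for small $r$. Let $\mu$ have mass at most 1 and be supported in $\{\mathrm{inj}\ge r^\epsilon\}$. Suppose that $\mu(\mathsf Q_\rho y)\le\rho^\alpha$ for all $y$ and all powers of two $\rho\in[r^2,r^{1/2}]$. Then $\nu_{\ell(r)}*\mu$ is $(\alpha+\epsilon,r,\epsilon)$-spread.*

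*Proof.* Put $\ell=\ell(r)$ and $\eta=cr^\epsilon$, with $c$ small. For a large constant $C$, let
$$\Omega(u,x)=B^H_{2\eta}(a_\ell u)^{-1}B^G_{Cr}(a_\ell u)x .$$
Call $(u,x)$ *good* if $\mu(\Omega(u,x))\le r^{\alpha+\epsilon_1}$. Here $\epsilon_1>0$ is small and comes from Proposition 12. It does not depend on $\epsilon$.

*Step 1: bad pairs have mass $O(r^{\epsilon_1})$.* Put $\sigma=r^{1/2}$. Consider a chart $\mathsf Q(4\eta,2\sigma)z$ that meets the support of $\mu$. Let $\mu_z$ be the image of $\mu$, restricted to this chart, under $b\exp(w)z\mapsto w$. For $r^{3/2}\le\rho\le r^{2/3}$ we have
$$\mu_z(w+B^V_\rho)\le\mu(\mathsf Q_{O(\rho)}\exp(w)z)\ll\rho^\alpha .$$

Let $x=b\exp(w)z$ lie in the smaller chart $\mathsf Q(\eta,\sigma)z$. A point of $\Omega(u,x)$ has the form $b'\exp(Z)x$ with $|a_\ell uZ|\ll r$, so $|Z|\ll r^{9/10}$. By the Baker–Campbell–Hausdorff formula it lies in the larger chart, with coordinate
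$$w'=w+(b^{-1}Z)_V+O(\sigma r^{9/10}).$$
Therefore $|a_\ell ub(w'-w)|\ll r$. Writing $ub=pu'$ as in (3), we obtain $|a_\ell u'(w'-w)|\ll r$. For each $x$, the law of $u'$ has bounded density on $B_2$.

Apply Proposition 12 with $\beta=\alpha/n$ to $\mu_z$, normalized and dilated by $1/r$. It shows that the bad pairs with $x\in\mathsf Q(\eta,\sigma)z$ have mass $\ll r^{\epsilon_1}\mu(\mathsf Q(4\eta,2\sigma)z)$.

Now integrate over $z$ against $m_X$. For either size of chart, a point in the support of $\mu$ lies in the chart for a set of $z$ of measure $\asymp\eta^{\dim H}\sigma^n$. This proves Step 1.

*Step 2: the image of the good pairs.* Fix $y$. By Lemma 3, the set $Ba_{-\ell}B^H_{\eta_0}$ is covered by $O(\eta^{-\dim H}\Delta_\ell)$ balls $B^H_\eta h_i$.

Suppose that $(u,x)$ is good and $a_\ell ux=b\exp(v)y\in\mathsf Q_ry$. Then $h=(a_\ell u)^{-1}b$ lies in some $B^H_\eta h_i$, and
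$$x=h\exp(v)y\in\Omega_i:=B^H_\eta h_i\exp(B^V_r)y\subset B^H_{2\eta}hB^G_{O(r)}h^{-1}x\subset\Omega(u,x).$$
So $\mu(\Omega_i)\le r^{\alpha+\epsilon_1}$ for each index $i$ that occurs.

Write $x=(hh_i^{-1})\exp(h_iv)h_iy$. The first two factors are smaller than the injectivity radius at $x$, so $i$ and $x$ determine $h$. By (2), they then confine $u$ to a set of measure $O(\Delta_\ell^{-1})$. Summing over $i$, the good pairs give $\mathsf Q_ry$ mass $\ll\eta^{-\dim H}r^{\alpha+\epsilon_1}$. Take $\epsilon=\epsilon_1/(\dim H+2)$. ∎

**Lemma 14.** *Let $\phi$ have mean zero, with $\|\phi\|_\infty+\mathrm{Lip}\,\phi\le1$. Then $\Psi_\ell(x)=\int_B\phi(a_\ell ux)\,du$ satisfies $\|\Psi_\ell\|_2\ll e^{-c_2\ell}$, for a constant $c_2>0$.*

*Proof.* Put $\eta=e^{-\epsilon\ell}$ with $\epsilon$ small. Split $\phi$ orthogonally into its $G_u$-invariant part and a remainder. Each part $\psi$ satisfies $\|g\psi-\psi\|_2\le d(g,e)$.

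At a cost $O(\eta)$, smooth the invariant part so that its Sobolev norm is $O(\eta^{-C})$. Expanding the square of the norm of its average gives matrix coefficients at the elements $a_\ell u'u^{-1}a_{-\ell}$. Outside a set of $(u,u')$ of measure $O(e^{-c\ell})$, these elements have norm $\gg e^{c\ell}$ in every simple factor. So (E) bounds the square by $O(\eta^{-C}e^{-c\ell})$.

The remainder is zero unless $G_u\cong V$. In that case we use the usual argument for relative property (T). Let $\Pi$ be the spectral measure of $G_u$ on $V^*\setminus\{0\}$. At a cost $O(\eta)$, replace $a_\ell u$ by $g=u^-a_\ell u$, with $u^-$ uniform in $B_\eta^{U^-}$. Put $E_g=\{\chi:|g\chi|\le|\chi|\}$. The element $g$ maps the complement of $E_g$ into $E_{g^{-1}}$. So for unit vectors $\psi,\psi'$ orthogonal to the $G_u$-invariants,
$$|\langle g\psi,\psi'\rangle|\le\|\Pi(E_g)\psi\|+\|\Pi(E_{g^{-1}})\psi'\|.$$
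By Lemma 2, each $\chi\ne0$ lies in $E_g\cup E_{g^{-1}}$ with probability $O(\eta^{-C}e^{-c\ell})$. By Cauchy–Schwarz and Fubini, the averaging operator has norm $O(\eta^{-C}e^{-c\ell})$ on this subspace. Taking $\epsilon$ small completes the proof. ∎

## 6. Proof of Theorem 1

Suppose that alternative (2) fails, and put $\mu_t=\nu_t*\delta_{x_0}$. Take $A_0$ large, so that $R$ is large and $\mathrm{ht}(x_0)\le R$.

By Lemma 5(b), $d_D(x_0)\gg T^{-1/A_2}$ for $1\le D\le R^c$. Hence $f_D(x_0)\ll T^{1/A_2}$. If $A_2$ is large, Lemma 6 gives $\int f_D\,d\mu_t\ll1$ for all $t\ge\frac12\log T$. For these $t$ and $D$, and all $\eta>0$,
$$\mu_t\{\mathrm{inj}<\eta\}\ll\eta^c,\qquad\mu_t\{d_D\le D^{-2/s'}\}\ll D^{-1}.\tag{10}$$

Say that $\alpha$ is *attained* if there is $\kappa\in(0,1)$, independent of $x_0,R,T$, such that $\mu_t$ is $(\alpha,r,\kappa)$-spread whenever
$$R^{-\kappa}\le r\le\kappa,\qquad t\ge\tfrac12\log T+\kappa^{-1}\log(1/r).$$
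We use (1) only at times at least $\frac12\log T$. Its error is then $O(T^{-c})=O(r^c)$.

**Some $\alpha_0>0$ is attained.** Given $r$, define $D$ and $t_1$ by $Dr=D^{-2/s'}$ and $D=e^{C_1t_1}$. By (10) and (B), outside a set of $\mu_{t-t_1}$-measure $O(r^c)$ we have
$$d_D(x)>Dr,\qquad\mathrm{ht}(x)^{C_1}\le e^{c_1t_1/2}.$$
For these $x$, Proposition 7 gives $(\nu_{t_1}*\delta_x)(\mathsf Q_ry)\le e^{-c_1t_1/2}$ for all $y$. This bound is a fixed positive power of $r$. Integrate over $x$ and use (1).

**Every $\alpha<n$ is attained.** Suppose $\alpha\in(0,n)$ is attained, and take $\epsilon$ from Proposition 13. From $\mu_{t-\ell(r)}$, remove the exceptional parts for the $O(\log(1/r))$ dyadic scales in $[r^2,r^{1/2}]$. Also remove the part where $\mathrm{inj}<r^\epsilon$. For a sufficiently small new $\kappa$, all these scales and times are in the permitted range. The mass removed is at most a fixed positive power of $r$.

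Proposition 13 and (1) now show that $\alpha+\epsilon$ is attained. Since $\epsilon$ is uniform on compact subsets of $(0,n)$, any given $\alpha<n$ is passed after a bounded number of steps.

**Equidistribution.** Fix an attained $\alpha\ge n-c_0c_2/2$, with its constant $\kappa$. Put $r=R^{-\kappa}$, $\ell=\ell(r)$ and $t=\log T-\ell$. If $A_1$ is large, then $\mu_t$ is $(\alpha,r,\kappa)$-spread.

Put $\eta=r^\epsilon$ with $\epsilon$ small, and $\mathsf Q=\mathsf Q(\eta,r)$. By (10) there is $\mu'\le\mu_t$, of mass $1-O(r^c)$ and supported in $\{\mathrm{inj}\ge C\eta\}$, such that $\mu'(\mathsf Qy)\le r^\alpha$ for all $y$.

After subtracting a constant and rescaling, we may take $\phi$ as in Lemma 14. By (3), we have $|\Psi_\ell(bx)-\Psi_\ell(x)|\ll\eta$ for $b\in B^H_\eta$. Also $\mathrm{Lip}\,\Psi_\ell\ll r^{-1/10}$. So $\Psi_\ell$ varies by $O(\eta)$ on $\mathsf Q^{-1}x$.

For $x$ in the support of $\mu'$, the set $\mathsf Q^{-1}x$ has Haar measure $\asymp\eta^{\dim H}r^n$. Averaging over it and using Lemma 14,
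$$\int|\Psi_\ell|\,d\mu'\ll\eta+\eta^{-\dim H}r^{-n}\int|\Psi_\ell(y)|\,\mu'(\mathsf Qy)\,dm_X(y)\ll\eta+\eta^{-\dim H}r^{\alpha-n+c_0c_2}.$$
For small $\epsilon$ this is $O(r^c)$. Finally, (1) gives
$$\int\phi\,d\mu_{\log T}=\int\Psi_\ell\,d\mu_t+O(T^{-c})=O(R^{-c}).$$
Since $R$ is large, halving the exponent absorbs the implied constant. This is alternative (1). ∎
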